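\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\tr}{tr}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\rhobar}{\overline{\rho}}
\newcommand{\chibar}{\overline{\chi}}
\newcommand{\zbar}{\overline{\zeta}}
\newcommand{\abar}{\overline{a}}

\title{The groups $\PSL_2(\F_{p^k})$ with $k$ odd as Galois groups over $\Q$}
\author{Claude}
\date{Autonomous unpublished manuscript}

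\begin{document}
\maketitle

\begin{abstract}
We show that, for every prime $p$, the group $\PSL_2(\F_{p^k})$ is a Galois group over $\Q$ for infinitely many odd integers $k$. We obtain the same conclusion for $\SL_2(\F_{p^k})$ over every totally imaginary number field.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $p$ be a prime, and let
\[ \sigma : G_\Q \to \PGL_2(\overline{\F}_p) \]
be the projective mod $p$ representation attached to a newform. (Our notation is collected in \S\ref{subsec_notation}.) Unless it is reducible, dihedral or exceptional, the image of $\sigma$ is conjugate to $\PSL_2(\F_{p^k})$ or $\PGL_2(\F_{p^k})$ for some integer $k \geq 1$, which we call the \emph{exponent}. The inverse Galois problem asks in particular whether every group $\PSL_2(\F_{p^k})$ occurs over $\Q$. To approach it through modular forms, one has to control the exponent and to decide between $\PSL_2$ and $\PGL_2$. The results closest to ours, due to Wiese \cite{Wie08}, Dieulefait--Wiese \cite{DW11} and Zywina \cite{Zyw15, Zyw23}, are as follows.

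\begin{theorem}\label{introthm_known}
The group $\PSL_2(\F_{p^k})$ is a Galois group over $\Q$ in the following cases:
\begin{enumerate}
\item For each fixed $p$, for infinitely many $k$.
\item For each fixed $k$, for a set of primes $p$ of positive density.
\item For $k = 1$ and all $p$, and for $k = 3$ and all odd $p \equiv \pm 2, \pm 3, \pm 4, \pm 6 \bmod 13$.
\end{enumerate}
\end{theorem}

When $p$ is odd, the odd exponents present a particular difficulty (cf. \cite[Remark 1.3]{Zyw23}). For a form of even weight and trivial character, the determinant of the mod $p$ representation maps onto $\F_p^\times$, and this group consists of squares in $\F_{p^k}$ only if $k$ is even. Moreover, the known way to make $k$ large in a fixed characteristic is to prescribe ramification at an auxiliary prime \cite{Wie08, KLS08}. This forces $k$ to be divisible by a chosen integer, but does nothing to prevent it from being even. To our knowledge, there has been no odd prime $p$ for which $\PSL_2(\F_{p^k})$ was known to occur for infinitely many odd $k$.

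We prove that this holds for every prime. In fact, the power of $2$ dividing the exponent can be prescribed exactly.

\begin{theorem}\label{introthm_main}
Let $q$ be a power of a prime $p$.
\begin{enumerate}
\item There are infinitely many odd integers $j$ such that $\PSL_2(\F_{q^j})$ is the Galois group of an extension of $\Q$ unramified outside $p$ and one other prime.
\item If $K$ is a totally imaginary number field, then there are infinitely many odd integers $j$ such that $\SL_2(\F_{q^j})$ is a Galois group over $K$.
\end{enumerate}
\end{theorem}

For $p \geq 5$ we can also keep the second ramified prime fixed, and bound the gaps between the exponents.

\begin{theorem}\label{introthm_fixed}
Let $p \geq 5$ and $\ell \equiv 3 \bmod 4$ be primes such that $\ell$ is a non-zero square modulo $p$. There is a constant $C = C(p, \ell)$ such that every interval $[x, Cx^2]$ with $x \geq 1$ contains an odd integer $k$ for which $\PSL_2(\F_{p^k})$ is the Galois group of an extension of $\Q$ unramified outside $p$ and $\ell$.
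\end{theorem}

The proofs use newforms of weight $p$ whose character $\chi$ is primitive, of conductor a power of $\ell$. Two observations are combined:
\begin{itemize}
\item The space of such forms has odd dimension.
\item After division by square roots of the values of $\chi$, the systems of Hecke eigenvalues are permuted by the absolute Galois group of a real cyclotomic field.
\end{itemize}
Some normalised system is therefore defined, modulo $p$, over an extension of odd degree of a finite field that we can choose. If the corresponding representation has large image, this fixes the power of $2$ in the exponent and also rules out $\PGL_2$.

It remains to show that the image is large. The main point is irreducibility, and here there are two cases. When $q \not\equiv 1 \bmod 4$, we arrange that the normalised Eisenstein systems have even degree, so that they cannot be the system just found. When $q \equiv 1 \bmod 4$, we let the conductor of $\chi$ grow and use Washington's theorem on class numbers in cyclotomic $\Z_\ell$-extensions \cite{Was78} to show that there are no Eisenstein congruences at all.

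\begin{remark}
The dimension is odd because of the contribution of the cusps to the dimension formula. For this reason we use ramified principal series at $\ell$, in place of the good dihedral primes of Khare--Wintenberger \cite{KW09} which guarantee irreducibility in \cite{Wie08}. The use of the numbers $a_v^2 / \chi(v)$ to identify the projective image goes back to Ribet \cite{Rib85}; see also \cite{Zyw23}.

The argument does not tell us which odd integers $j$ occur, so it does not solve the inverse Galois problem for all of the groups $\PSL_2(\F_q)$. Nor does it give $\SL_2(\F_{q^j})$ over a field with a real place when $q$ is odd, since representations attached to newforms are odd.
\end{remark}

The paper is organised as follows. In \S\ref{sec_newforms} we establish the facts that we need about newforms of prime power level. In \S\ref{sec_images} we deduce a criterion for one of these forms to have projective image $\PSL_2$ of an extension of odd degree. In \S\ref{sec_Q} we choose the character, and prove Theorem \ref{introthm_main}(1) and Theorem \ref{introthm_fixed}. In \S\ref{sec_imaginary} we lift the projective representations to $\SL_2$ and prove Theorem \ref{introthm_main}(2).

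\subsection{Notation}\label{subsec_notation}

We regard $\overline{\Q}$ as a subfield of $\mathbb{C}$, and denote complex conjugation by $z \mapsto z^c$. The absolute Galois group of a number field $K$ is $G_K$. For a prime $v$, we let $I_v \subset G_v \subset G_\Q$ be an inertia and a decomposition group, and $\Frob_v \in G_v$ an arithmetic Frobenius element. Statements about ramification refer to finite places only. Dirichlet characters are viewed as characters of $G_\Q$ by the rule $\chi(\Frob_v) = \chi(v)$.

We fix a prime $p$ and an embedding $\overline{\Q} \to \overline{\Q}_p$. The maximal ideal of $\overline{\Z}_p$ is $\m$, and a bar denotes reduction modulo $\m$. If $\alpha \in \overline{\F}_p^\times$, then $\lambda(\alpha)$ is the unramified character of a decomposition group which sends Frobenius to $\alpha$. We write $\omega_2$ for a fundamental character of $I_p$ of level two; it has order $p^2 - 1$. The generalised Bernoulli numbers of $\chi$ are denoted by $B_{n, \chi}$.

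\section{Newforms of prime power level}\label{sec_newforms}

Throughout this section and the next, we fix the following data:
\begin{itemize}
\item A prime $\ell \neq p$ with $\ell \equiv 3 \bmod 4$. If $p \leq 3$, we require that $\ell \equiv -1 \bmod 24$.
\item A primitive Dirichlet character $\chi$ of conductor $N = \ell^a$, with $\chi(-1) = (-1)^p$, whose order $h$ is prime to $p$ and greater than $5$. We require that $\chi(x) = 1$ for every solution of $x^2 + x + 1 \equiv 0 \bmod N$.
\item A primitive $2h$-th root of unity $\zeta \in \overline{\Q}$.
\end{itemize}
Since $\chi$ is primitive, the space $S_p(N, \chi)$ of cusp forms of weight $p$, level $N$ and character $\chi$ has a basis $\mathcal{F}$ consisting of normalised newforms. We write $d = |\mathcal{F}|$, and $a_n(f)$ for the Fourier coefficients of $f$. If $f \in \mathcal{F}$ and $v \neq \ell$ is prime, then the formula for the adjoint of the Hecke operator $T_v$ gives
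\begin{equation}\label{eqn_adjoint}
a_v(f)^c = \chi(v)^{-1} a_v(f).
\end{equation}

\subsection{Residual representations}

Each $f \in \mathcal{F}$ has an associated semisimple representation $\rhobar_f : G_\Q \to \GL_2(\overline{\F}_p)$. We recall its local properties. They take a simple form in weight $p$, because the $(p-1)$-st power of the mod $p$ cyclotomic character is trivial.

\begin{proposition}\label{prop_local}
Let $f \in \mathcal{F}$, and write $a_n = a_n(f)$.
\begin{enumerate}
\item We have $\det \rhobar_f = \chibar$. If $v \neq p, \ell$, then $\rhobar_f$ is unramified at $v$ and $\tr \rhobar_f(\Frob_v) = \abar_v$.
\item We have $\rhobar_f|_{G_\ell} \cong \lambda(\abar_\ell) \oplus \lambda(\abar_\ell)^{-1} \chibar$.
\item If $\abar_p \neq 0$, then the semisimplification of $\rhobar_f|_{G_p}$ is $\lambda(\abar_p) \oplus \lambda(\chibar(p) / \abar_p)$.
\item If $\abar_p = 0$, then $\rhobar_f|_{G_p}$ is irreducible and $\rhobar_f|_{I_p} \cong \omega_2^{p-1} \oplus \omega_2^{p(p-1)}$.
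\item If $p = 2$, then the field cut out by $\rhobar_f$ does not contain $\sqrt{2}$.
\end{enumerate}
\end{proposition}
\begin{proof}
Part (1) is the defining property of $\rhobar_f$. The analogue of (2) for the $p$-adic representation is a case of local-global compatibility (\cite{Car86}; see \cite[Theorem 3.26]{Hid00}). As $I_\ell$ acts through a group of order prime to $p$, every stable lattice is the sum of its two eigenspaces, and (2) follows. Parts (3) and (4) are theorems of Deligne and Fontaine, valid in weights between $2$ and $p + 1$ \cite[Theorems 2.5 and 2.6]{Edi92}.

If $p = 2$, then $f$ has weight $2$ and odd level, so $\rhobar_f$ factors through the Galois group of the $2$-division field of an abelian variety with good reduction at $2$. By \cite[Th\'eor\`eme A]{Fon85}, the ramification groups $G_2^u$ with $u > 1$ (in the usual upper numbering) act trivially on this field. The extension $\Q_2(\sqrt{2}) / \Q_2$ has conductor $8$, so its ramification break is at $u = 2$. This proves (5).
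\end{proof}

\subsection{Fields of Hecke eigenvalues}

\begin{lemma}\label{lem_odd}
The integer $d$ is odd, and $d \leq pN$.
\end{lemma}
\begin{proof}
For a primitive character of conductor $\ell^a$, the dimension formula of Cohen--Oesterl\'e \cite{CO77} reads
\[ d = \frac{(p-1)(\ell+1)\ell^{a-1}}{12} - 1 + \gamma_4 \sum_{x^2 + 1 \equiv 0} \chi(x) + \gamma_3 \sum_{x^2 + x + 1 \equiv 0} \chi(x), \]
where $x$ runs over $\Z / N\Z$, and $\gamma_4 \in \{0, \pm \frac14\}$ and $\gamma_3 \in \{0, \pm \frac13\}$ depend only on the weight. The first sum is empty because $\ell \equiv 3 \bmod 4$. The second is $0$ or $2$, by our assumption on $\chi$ (note that $N > 3$). This gives the upper bound, and shows that
\[ 3d \equiv \frac{(p-1)(\ell+1)}{4} \, \ell^{a-1} + 1 \bmod 2. \]
Finally, $(p-1)(\ell+1)$ is divisible by $8$: for odd $p$ because $4 \mid \ell + 1$, and for $p = 2$ because $24 \mid \ell + 1$.
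\end{proof}

\begin{lemma}\label{lem_field}
There exist a newform $f \in \mathcal{F}$ and an extension $F$ of $\F_p(\zbar + \zbar^{-1})$, of odd degree at most $d$, with the following property. For every prime $v \neq \ell$, including $v = p$, the element $\abar_v(f)^2 / \chibar(v)$ is the square of an element of $F$.
\end{lemma}
\begin{proof}
For each prime $v \neq \ell$, choose a power $\xi_v$ of $\zeta$ with $\xi_v^2 = \chi(v)$. To $f \in \mathcal{F}$ we attach the sequence of algebraic integers
\[ b(f) = \big( \xi_v^{-1} a_v(f) \big)_{v \neq \ell}. \]
By multiplicity one, these sequences form a set $\mathcal{B}$ of cardinality $d$.

If $\gamma \in G_{\Q(\zeta)}$, then the conjugate newform $f^\gamma$ lies in $\mathcal{F}$ and $\gamma(b(f)) = b(f^\gamma)$. By \eqref{eqn_adjoint}, complex conjugation fixes $b(f)$. Since $G_{\Q(\zeta + \zeta^{-1})}$ is generated by $G_{\Q(\zeta)}$ and complex conjugation, it permutes $\mathcal{B}$. So does its decomposition group at our chosen place above $p$.

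By Lemma \ref{lem_odd}, this decomposition group has an orbit in $\mathcal{B}$ of odd cardinality $e \leq d$. If $b(f)$ belongs to this orbit, then its entries generate an extension of $\Q_p(\zeta + \zeta^{-1})$ of degree $e$. Let $F$ be the residue field of that extension. The ring of integers of $\Q(\zeta + \zeta^{-1})$ is $\Z[\zeta + \zeta^{-1}]$, so the residue field of $\Q_p(\zeta + \zeta^{-1})$ is $\F_p(\zbar + \zbar^{-1})$. The degree of $F$ over this field divides $e$, and $F$ has the required property.
\end{proof}

\subsection{Eisenstein congruences}

We next examine what happens when $\rhobar_f$ is reducible. The second part of the following lemma uses a standard argument of Serre and Swinnerton-Dyer (cf. \cite{SD73}).

\begin{lemma}\label{lem_eisenstein}
Let $f \in \mathcal{F}$, and suppose that $\rhobar_f$ is reducible. Then:
\begin{enumerate}
\item $\abar_p(f)$ is equal to $1$ or to $\chibar(p)$.
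\item If $p$ is odd and $\chi(p) \neq 1$, then at least one of $B_{1, \chi}$ and $B_{1, \chi^{-1}}$ lies in $\m$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Proposition \ref{prop_local}, we have $\abar_p(f) \neq 0$, and $\rhobar_f$ is a sum of two characters which are unramified outside $\ell$. One of them is also unramified at $\ell$, and is therefore trivial. Thus $\rhobar_f \cong 1 \oplus \chibar$. Restricting to $G_p$ gives (1), and restricting to $G_\ell$ gives $\abar_\ell(f) = 1$.

The complex conjugate $f^c$ is a newform of character $\chi^{-1}$, and $\rhobar_{f^c} \cong \rhobar_f \otimes \chibar^{-1}$ by \eqref{eqn_adjoint}. In proving (2) we may replace $(f, \chi)$ by $(f^c, \chi^{-1})$. Using \eqref{eqn_adjoint} with $v = p$, we may therefore assume that $\abar_p(f) = 1$. Consider the Eisenstein series
\[ g(z) = \beta + \sum_{n \geq 1} \Big( \sum_{t \mid n} \chi(t) t^{p-1} \Big) e^{2 \pi i n z}, \qquad \beta = - \frac{B_{p, \chi}}{2p}, \]
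of weight $p$, level $N$ and character $\chi$. We have $a_v(f) \equiv a_v(g) \bmod \m$ for all primes $v$, including $p$ and $\ell$. The Hecke relations then give $a_n(f) \equiv a_n(g) \bmod \m$ for all $n \geq 1$.

If $\beta \notin \m$, then $\beta^{-1}(g - f)$ reduces to a mod $p$ modular form of weight $p$ on $\Gamma_1(N)$ with Fourier expansion $1$. Two mod $p$ forms with the same non-zero expansion have weights congruent modulo $p - 1$ \cite[\S 4]{Gro90}, so this is impossible for odd $p$. Hence $B_{p, \chi} / p \in \m$. The Kummer congruence
\[ \big( 1 - \chi(p) p^{p-1} \big) \frac{B_{p, \chi}}{p} \equiv \big( 1 - \chi(p) \big) B_{1, \chi} \bmod \m \]
holds by \cite[Theorem 5.11 and Corollary 5.13]{Was97}. As $\chi(p)$ is a non-trivial root of unity of order prime to $p$, the factor $1 - \chi(p)$ is a unit. We conclude that $B_{1, \chi} \in \m$.
\end{proof}

The conclusion of Lemma \ref{lem_eisenstein}(2) can be excluded by increasing the conductor of $\chi$.

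\begin{theorem}[Washington]\label{thm_washington}
Suppose that $p$ is odd, and let $\theta$ be an odd Dirichlet character of conductor $\ell$. Then $B_{1, \theta \psi} \notin \m$ for all but finitely many Dirichlet characters $\psi$ whose order and conductor are powers of $\ell$.
\end{theorem}
\begin{proof}
This is the analytic form of the main theorem of \cite{Was78}, which states that the $p$-part of the class number is bounded in the cyclotomic $\Z_\ell$-extension of an abelian field. See also \cite{Sin87}.
\end{proof}

\section{Images of projective representations}\label{sec_images}

We keep the data fixed in \S\ref{sec_newforms}, and put
\[ E = \F_p(\zbar^2 + \zbar^{-2}). \]
Since $\zbar^2$ has order $h$, the cardinality of $E$ is the least power $p^i$, $i \geq 1$, which is congruent to $\pm 1$ modulo $h$. All of our results will be deduced from the following criterion.

\begin{theorem}\label{thm_criterion}
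Suppose given a power $Q$ of $p$ and a sign $\varepsilon \in \{\pm 1\}$ such that:
\begin{enumerate}
\item $\zbar^Q = \zbar^\varepsilon$ (so that $E \subset \F_Q$), and $[\F_Q : E]$ is odd.
\item $\chi(p)^2 \neq 1$.
\item If $\varepsilon = 1$, then $p$ is odd and neither $B_{1, \chi}$ nor $B_{1, \chi^{-1}}$ lies in $\m$.
\end{enumerate}
Then there exist $f \in \mathcal{F}$ and an extension $F_0 / E$, of odd degree at most $pN$, such that the projective image of $\rhobar_f$ is conjugate to $\PSL_2(F_0)$.
\end{theorem}
\begin{proof}
The element $\zbar + \zbar^{-1}$ lies in $\F_Q$, and its square lies in $E$. As $[\F_Q : E]$ is odd, it lies in $E$. Thus $E = \F_p(\zbar + \zbar^{-1})$. Let $f$ and $F$ be given by Lemma \ref{lem_field}, so that $[F : E]$ is odd and at most $pN$. We write $\sigma : G_\Q \to \PGL_2(\overline{\F}_p)$ for the projectivisation of $\rhobar_f$, and $H$ for its image. By Proposition \ref{prop_local}(2), the group $\sigma(G_\ell)$ is abelian and $\sigma(I_\ell)$ is cyclic of order $h$.

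\begin{lemma}
The representation $\rhobar_f$ is irreducible.
\end{lemma}
\begin{proof}
If $\varepsilon = 1$, this follows from Lemma \ref{lem_eisenstein}(2). Suppose that $\varepsilon = -1$ and that $\rhobar_f$ is reducible. By Lemma \ref{lem_eisenstein}(1), we have $\abar_p(f)^2 / \chibar(p) = \chibar(p)^{\pm 1}$, so $\chibar(p) \in F$. On the other hand, $\chibar(p)$ lies in $E(\zbar^2)$, which has degree at most $2$ over $E$. It follows that $\chibar(p) \in E$. Then $\chibar(p) = \chibar(p)^Q = \chibar(p)^{-1}$. Since $h$ is prime to $p$, this contradicts (2).
\end{proof}

\begin{lemma}
The group $H$ is not dihedral.
\end{lemma}
\begin{proof}
Suppose that it is, and let $R$ be its cyclic subgroup of index $2$. Every element of $H$ outside $R$ has order $2$, so $\sigma(I_\ell) \subset R$. The quadratic field $M$ cut out by $H / R$ is therefore ramified at $p$ and nowhere else.

Suppose that $p \geq 5$. Since $\rhobar_f$ is irreducible, $H$ has no non-trivial normal $p$-subgroup, and so has order prime to $p$. The group $\sigma(I_p)$ is then cyclic. It is not contained in $R$, so it has order $2$. But parts (3) and (4) of Proposition \ref{prop_local} show that its order is either $1$ or the order of $\omega_2^{(p-1)^2}$, namely $(p+1)/2 \geq 3$. This is a contradiction.

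Suppose that $p \leq 3$. The abelian group $\sigma(G_\ell)$ contains an element of $R$ of order greater than $2$, so it is contained in $R$. Thus $\ell$ splits in $M$. As $\ell \equiv -1 \bmod 24$, it is inert in $\Q(\sqrt{-3})$, $\Q(\sqrt{-1})$ and $\Q(\sqrt{-2})$. This leaves only $p = 2$ and $M = \Q(\sqrt{2})$, which is excluded by Proposition \ref{prop_local}(5).
\end{proof}

Since $h > 5$, the group $H$ is not isomorphic to $A_4$, $S_4$ or $A_5$. By Dickson's classification of the finite subgroups of $\PGL_2(\overline{\F}_p)$ \cite{Dic01}, we may assume after conjugation that $H = \PSL_2(F_0)$ or $H = \PGL_2(F_0)$, for some finite field $F_0$.

Consider the class function $u = \tr^2 / \det$ on $\PGL_2(\overline{\F}_p)$. For $v \neq p, \ell$ we have $u(\sigma(\Frob_v)) = \abar_v(f)^2 / \chibar(v)$. By the Chebotarev density theorem, every value of $u$ on $H$ is the square of an element of $F$. The values of $u$ on $\PSL_2(F_0)$ are the squares in $F_0$, and these generate $F_0$, so $F_0 \subset F$. The value $2 + \zbar^2 + \zbar^{-2}$ is attained on $\sigma(I_\ell)$, so $E \subset F_0$. In particular, both $[F_0 : E]$ and $[F : F_0]$ are odd, and $[F_0 : E] \leq pN$.

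If $p = 2$, then $\PSL_2(F_0) = \PGL_2(F_0)$ and we are done. If $p$ is odd, let $\alpha \in F_0$ be a non-square. It remains a non-square in $F$. The matrix $\left( \begin{smallmatrix} 1 & -\alpha \\ 1 & 0 \end{smallmatrix} \right)$ has $u = \alpha^{-1}$, so its class does not lie in $H$. Hence $H = \PSL_2(F_0)$.
\end{proof}

\section{Galois groups over $\Q$}\label{sec_Q}

We now choose the prime $\ell$ and the character $\chi$. The next theorem contains Theorem \ref{introthm_main}(1). The additional control over $\ell$ will be used in \S\ref{sec_imaginary}.

\begin{theorem}\label{thm_Q}
Let $q = p^m$, let $L / \Q$ be a finite Galois extension, and let $J \geq 1$. Then there exist:
\begin{enumerate}
\item A prime $\ell \neq p$ with $\ell \equiv 3 \bmod 4$, unramified in $L$, whose Frobenius class in $\Gal(L / \Q)$ is that of complex conjugation.
\item A Dirichlet character $\chi$ of $\ell$-power conductor with $\chi(-1) = (-1)^p$.
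\item A representation $\rhobar : G_\Q \to \GL_2(\overline{\F}_p)$ of determinant $\chibar$, unramified outside $p$ and $\ell$, with projective image $\PSL_2(\F_{q^j})$ for some odd $j \geq J$.
\end{enumerate}
\end{theorem}
\begin{proof}
We may enlarge $L$ so that it contains the $24p$-th roots of unity. Put $\varepsilon = 1$ if $q \equiv 1 \bmod 4$, and $\varepsilon = -1$ otherwise. Let $j_0$ be an odd integer greater than $J$, than $6$, and than every prime ramified in $L$. By Zsigmondy's theorem \cite{Zsi92}, every integer greater than $6$ is the order of $p$ modulo some prime. We choose a prime $n$ modulo which $p$ has order $m j_0$ if $\varepsilon = 1$, and order $2 m j_0$ if $\varepsilon = -1$. Then $q^{j_0} \equiv \varepsilon \bmod n$. As $n > j_0$, the prime $n$ is unramified in $L$.

Let $L'$ be the splitting field of $X^n - p$ over $\Q$. Its Galois group is $\F_n \rtimes \F_n^\times$. Every non-trivial Galois subextension of $L' / \Q$ meets the $n$-th cyclotomic field non-trivially, and so is ramified at $n$. Hence $L \cap L' = \Q$. By the Chebotarev density theorem there is a prime $\ell$, unramified in $L L'$, whose Frobenius acts as complex conjugation on $L$ and with order $n$ on $L'$. This prime satisfies
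\[ \ell \equiv -1 \bmod 24p, \qquad \ell \equiv 1 \bmod n, \]
and $p$ is not an $n$-th power modulo $\ell$. As $\ell \equiv 2 \bmod 3$, the polynomial $x^2 + x + 1$ has no root modulo $\ell$.

Let $\theta$ be a character of conductor $\ell$, of order $2n$ if $p$ is odd and of order $n$ if $p = 2$. Since $\ell \equiv 3 \bmod 4$, we have $\theta(-1) = (-1)^p$. The order of $\theta(p)$ is divisible by $n$.

Suppose first that $\varepsilon = -1$. We take $\chi = \theta$ and $Q = q^{j_0}$. If $p$ is odd, then $\zbar$ has order $4n$ and $Q \equiv -1 \bmod 4n$. If $p = 2$, then $\zbar$ has order $n$ and $Q \equiv -1 \bmod n$. In both cases $\zbar^Q = \zbar^{-1}$. Since $p$ has order $2 m j_0$ modulo $n$, we have $E = \F_Q$. The hypotheses of Theorem \ref{thm_criterion} are satisfied.

Suppose next that $\varepsilon = 1$, so that $p$ is odd. We take $\chi = \theta \psi$, where $\psi$ has conductor $\ell^a$ and order $\ell^{a-1}$. Applying Theorem \ref{thm_washington} to $\theta$ and $\theta^{-1}$, we can choose $a \geq 2$ so that neither $B_{1, \chi}$ nor $B_{1, \chi^{-1}}$ lies in $\m$. We have $h = 2n\ell^{a-1}$, and the order of $\chi(p)$ is divisible by $n$. The prime $\ell$ splits in the real field $\Q(\sqrt{p}) \subset L$, so $p$ is a square modulo $\ell$. Since $\ell \equiv 3 \bmod 4$, the order $j_1$ of $p$ modulo $\ell^{a-1}$ is odd. We take $Q = q^{j_0 j_1}$, so that $Q \equiv 1 \bmod 2h$. No power of $p$ is congruent to $-1$ modulo $\ell$. Therefore $|E| \equiv 1 \bmod h$, and in particular $|E| \equiv 1 \bmod n$. This gives $\F_{q^{j_0}} \subset E \subset \F_Q$, and the hypotheses of Theorem \ref{thm_criterion} are again satisfied.

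In each case $E$ is an extension of $\F_{q^{j_0}}$ of odd degree. The field $F_0$ of Theorem \ref{thm_criterion} is thus $\F_{q^j}$ for an odd multiple $j$ of $j_0$, and we take for $\rhobar$ a suitable conjugate of $\rhobar_f$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{introthm_fixed}]
Let $\eta$ be the quadratic character of conductor $\ell$, which is odd. For $a \geq 2$ let $\chi = \eta \psi$, where $\psi$ has conductor $\ell^a$ and order $\ell^{a-1}$. Then $h = 2 \ell^{a-1}$. If $\ell = 3$, the congruence $x^2 + x + 1 \equiv 0 \bmod \ell^a$ has no solution. If $\ell \neq 3$, its solutions have order $3$, which is prime to $h$. So the requirements of \S\ref{sec_newforms} are met.

Put $\varepsilon = (-1)^{(p-1)/2}$. By quadratic reciprocity, $\varepsilon p$ is a square modulo $\ell$, so its order $j$ modulo $\ell^{a-1}$ is odd. The integer $Q = p^j$ satisfies $Q \equiv \varepsilon \bmod 2h$, which gives condition (1) of Theorem \ref{thm_criterion}. Condition (2) holds for large $a$ because $p$ has infinite order in $\Z_\ell^\times$, and condition (3) holds for large $a$ by Theorem \ref{thm_washington}.

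For each large $a$ we therefore obtain an extension of $\Q$, unramified outside $p$ and $\ell$, with group $\PSL_2(\F_{p^k})$, where $k$ is odd and
\[ [E : \F_p] \leq k \leq p \ell^a [E : \F_p]. \]
The degree $[E : \F_p]$ is the order of $p$ in $(\Z / \ell^{a-1} \Z)^\times / \{\pm 1\}$. For large $a$ it equals $\kappa \ell^a$, where $\kappa > 0$ is independent of $a$. Thus $\kappa \ell^a \leq k \leq p \kappa \ell^{2a}$. The theorem follows on taking the least admissible $a$ with $\kappa \ell^a \geq x$.
\end{proof}

\section{Galois groups over totally imaginary fields}\label{sec_imaginary}

For odd $p$, the projective representations of Theorem \ref{thm_Q} do not lift to $\SL_2$. The obstruction is supported at $\ell$ and at the real place, and we have enough freedom in the choice of $\ell$ to make it vanish over a given totally imaginary field. This gives the remaining part of Theorem \ref{introthm_main}.

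\begin{theorem}
Let $K$ be a totally imaginary number field, and let $q$ be a power of $p$. Then $\SL_2(\F_{q^j})$ is a Galois group over $K$ for infinitely many odd integers $j$.
\end{theorem}
\begin{proof}
Let $L$ be the Galois closure of $K / \Q$, and let $J > [L : \Q]$. Let $\ell$, $\chi$, $\rhobar$ and $j$ be given by Theorem \ref{thm_Q}. The group $\PSL_2(\F_{q^j})$ is simple, of order greater than $[L : \Q]$. It is therefore also the projective image of $\rhobar|_{G_L}$, and hence of $\rhobar|_{G_K}$. If $p = 2$, there is nothing more to prove, so we assume that $p$ is odd.

As $K$ is totally imaginary, complex conjugation has no fixed point on the set of embeddings of $K$ in $L$. Every prime of $K$ above $\ell$ consequently has residue degree $2$. The quaternion algebra $(-1, -\ell)_\Q$ is ramified exactly at $\ell$ and at the real place, so it is split by $K$. Equivalently, $-\ell$ is a sum of two squares in $K$. By \cite[Theorem 1.2.4]{Ser92}, the extension $K(\sqrt{-\ell}) / K$ embeds in a cyclic extension of degree $4$. In other words, if $\eta$ is the quadratic character of conductor $\ell$, then $\eta|_{G_K}$ is the square of a character of $G_K$.

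Since $\chi$ is odd and $\ell \equiv 3 \bmod 4$, the character $\chi \eta$ has odd order, and so is also a square. We can thus write $\chibar|_{G_K} = \mu^2$ for some $\mu : G_K \to \overline{\F}_p^\times$. The representation $\rhobar|_{G_K} \otimes \mu^{-1}$ has trivial determinant and projective image $\PSL_2(\F_{q^j})$. Its image is therefore a subgroup of index at most $2$ in $\SL_2(\F_{q^j})$. This group is perfect, so the image is the whole of it. As $J$ can be taken arbitrarily large, the theorem is proved.
\end{proof}

\end{document}
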